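\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{claim}{Claim}
\newtheorem*{theorem*}{Theorem}
\DeclareMathOperator{\ad}{ad}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}
\title{Product Formulas: High Order and Quasipolynomial Length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A product formula approximates $e^{t(H_1+\dots+H_\Gamma)}$ by a product of
exponentials of the individual terms. It has order $k$ if the two Taylor series
agree through $t^k$. Formulas of every order have been known since around 1990.
However, the classical constructions use $\exp(\Theta(k))$ exponentials, and the
number of equations that the coefficients must satisfy is also exponential in $k$.
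We show that exponential length is not necessary. Our main results are:
\begin{enumerate}
\item For every $k$ there is an explicit product formula of order $k$ with
$\Gamma\cdot\exp(O(\log^2k))$ exponentials and coefficients in $[-1,1]$.
\item Product formulas simulate a Hamiltonian for normalized time $\tau\ge 1$ to error
$\epsilon$ with $\Gamma\tau\cdot\exp(O((\log\log(\tau/\epsilon))^2))$ exponentials.
With Suzuki's formulas the last factor is $\exp(O(\sqrt{\log(\tau/\epsilon)}))$.
\item Any bounded-degree local Hamiltonian on $n$ qubits can be simulated for time
$T\geq 1$ with $nT\cdot\exp(O((\log\log(nT/\epsilon))^2))$ gates. No ancillas and no
geometric assumptions are needed.
\item The length $\exp(O(\log^2k))$ also suffices for exponentials of commutators,
and of any fixed homogeneous Lie polynomial.
\end{enumerate}
The proof turns the order conditions
into a moment problem for a one-dimensional mixture.
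\end{abstract}

\section{Introduction}

Suppose that we can apply $e^{tH_1},\dots,e^{tH_\Gamma}$ for any real $t$, and that we
want to apply $e^{tH}$, where $H=H_1+\dots+H_\Gamma$ and the terms do not commute.
The oldest answer is the Lie--Trotter formula~\cite{Trotter}
\[
S_1(t)=e^{tH_1}e^{tH_2}\cdots e^{tH_\Gamma}=e^{tH}+O(t^2).
\]
More generally, a \emph{product formula} of length $N$ is an expression
\[
S(t)=e^{a_1tH_{\gamma_1}}e^{a_2tH_{\gamma_2}}\cdots e^{a_NtH_{\gamma_N}}
\]
with real coefficients $a_j$. It has \emph{order} $k$ if $S(t)=e^{tH}+O(t^{k+1})$ for
every choice of the $H_\gamma$. Such formulas, also called splitting methods, are a
basic tool in the numerical solution of differential equations~\cite{BCM}, and they
gave the first algorithm for quantum simulation~\cite{Lloyd}. The basic question about
them is how long a formula of order $k$ has to be.

Creutz and Gocksch~\cite{CG}, Yoshida~\cite{Yoshida} and
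Suzuki~\cite{Suzuki90,Suzuki91} showed that every order can be reached. Their
recursions raise the order by two while multiplying the length by three or by five,
which gives length $O(\Gamma\,3^{k/2})$ or $O(\Gamma\,5^{k/2})$. Numerical searches
have found much better formulas of small fixed order (see~\cite{BCM,Morales}), but we
know of no earlier bound for general $k$ that is subexponential. Counting parameters
suggests that there should be none. Already for $\Gamma=2$ there is one polynomial
condition on the $a_j$ for each basis element of the free Lie algebra of degree at most
$k$, and there are $\Theta(2^k/k)$ of these.

The exponential length is what limits product formulas as quantum algorithms. After
optimizing the order, Berry et al.~\cite{BACS} obtain a cost whose dependence on the
error $\epsilon$ is $\exp(O(\sqrt{\log(1/\epsilon)}))$. Later algorithms achieve
$\mathrm{polylog}(1/\epsilon)$, but they are not product formulas. Some use ancillas and
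controlled operations~\cite{BCCKS,LC,LKW}. Others extrapolate measured expectation
values and do not prepare the evolved state~\cite{WW}.

In this paper we show that the parameter count is misleading: quasipolynomial length
suffices.

\subsection{Our Results}

A \emph{composition} of $S$ of \emph{size} $m$ is a product
$S(c_1t)^{\pm1}\cdots S(c_mt)^{\pm1}$ with $c_1,\dots,c_m\in(0,1]$. The inverse of a
product formula is obtained by reversing it and negating its coefficients. So a
composition of size $m$ of a formula of length $N$ is a formula of length $mN$.

\subsubsection{Formulas}

\begin{theorem}\label{thm:main}
Let $k\ge1$ and $s=\lceil\log_2(k+1)\rceil$. There is a composition of the Lie--Trotter
formula that has order $k$ and size at most $2^{3s^2/2+5s}$. In particular, for
$k\ge 2$ there is a product formula of order $k$ and length
$\Gamma\cdot\exp(O(\log^2k))$ with all coefficients in $[-1,1]$.
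\end{theorem}

The step sizes are explicit and do not depend on $\Gamma$. They are built from the nodes
of Gauss--Jacobi quadrature rules. Some coefficients are negative, as they must be
beyond order two~\cite{Suzuki91}. The theorem is an asymptotic statement, and our count
overtakes the classical recursions only at orders above one hundred.

Our actual result is that the order of any formula can be doubled at polynomial cost
(Theorem~\ref{thm:double}). This is not special to sums, and it also gives the following.

\begin{theorem}\label{thm:lie}
Let $Z$ be a real homogeneous Lie polynomial of degree $d$ in $H_1,\dots,H_\Gamma$. For
every $k\ge2$ there is a product formula of length $\exp(O(\log^2k))$ that equals
$e^{t^dZ}+O(t^{k+1})$. The implied constant in the length depends only on $Z$.
\end{theorem}

For comparison, the formulas of Childs and Wiebe~\cite{CW13} for $e^{t^2[H_1,H_2]}$ and
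for nested commutators have length exponential in $k$.

\subsubsection{Simulation}

Now let the $H_\gamma$ be Hermitian matrices and put $\Lambda=\sum_\gamma\|H_\gamma\|$.
We want to approximate $e^{-iTH}$ in operator norm by a product of exponentials
$e^{-i\theta H_\gamma}$ with $\theta$ real.

\begin{theorem}\label{thm:sim}
Let $T,\epsilon>0$ and $L=\log_2(4+\Lambda T/\epsilon)$. There is a product of
\[
\Gamma\,\lceil\Lambda T\rceil\cdot\exp(O(\log^2L))
\]
exponentials that is within $\epsilon$ of $e^{-iTH}$.
\end{theorem}

The bound of~\cite{BACS} has $\exp(O(\sqrt L))$ in place of $\exp(O(\log^2L))$. One
attraction of product formulas is that their error is governed by
commutators~\cite{CS,CSTWZ}, which are small for local Hamiltonians. Our formulas keep
this property.

\begin{theorem}\label{thm:local}
Suppose that $H$ acts on $n$ qubits, that each $H_\gamma$ is supported on a nonempty set
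of at most $w$ qubits, and that the terms touching any one qubit have total norm at most
$J$. Let $L=\log_2(4+nJT/\epsilon)$. There is a product of
\[
\Gamma\,\lceil wJT\rceil\cdot\exp(O(\log^2L))
\]
exponentials that is within $\epsilon$ of $e^{-iTH}$.
\end{theorem}

Suppose that $w$, $J$ and the number of terms touching each qubit are bounded, and that
$T\ge1$. Then Theorem~\ref{thm:local} gives $nT\cdot\exp(O((\log\log(nT/\epsilon))^2))$
gates, each acting on at most $w$ qubits. On a lattice of fixed dimension, Haah et
al.~\cite{HHKL} obtain the better bound $nT\cdot\mathrm{polylog}(nT/\epsilon)$ by an
algorithm that relies on the geometry. For a general bounded-degree interaction graph,
such as an expander, the best earlier gate count that we know of for any algorithm is
$nT\cdot\exp(O(\sqrt{\log(nT/\epsilon)}))$. It comes from Suzuki's formulas and the
commutator bounds of~\cite{CSTWZ}.

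\subsection{Our Techniques}

A product formula is a string over the alphabet $\{1,\dots,\Gamma\}$ whose letters carry
real weights. Its Taylor coefficients through $t^k$ are weighted counts of its
subsequences of length at most $k$. The order conditions therefore prescribe a weighted
version of the \emph{$k$-deck} of the string, an object that is familiar from trace
reconstruction.

Our approach resembles the treatment of sparse trace reconstruction by Krishnamurthy,
Mazumdar, McGregor and Pal~\cite{KMMP}. They replace a question about the arrangement of
symbols in a string by a question about a one-dimensional mixture whose weights have
bounded precision. They then study that mixture through its generating function. Their
aim is to tell mixtures apart. We make the same kind of reduction, and use it to make one
mixture imitate another.

Theorem~\ref{thm:main} is proved by repeatedly doubling the order. If $S$ has order $k$,
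then its error enters linearly up to degree $2k+1$. In this range, a suitable signed
mixture of the formulas $S(t/m)^m$ has no error at all. This much is the known
multi-product extrapolation~\cite{BCR,CW12,LKW}. The same linear range was used by Cho,
Berry and Hsieh~\cite{CBH} to double the order with randomized formulas. We make the
weights small by including one very fine subdivision, an idea that appears
in~\cite{CW12}.

The obstacle is that a mixture is not a product. Series close to the identity add when
they are multiplied, so a product can realize a mixture with \emph{integer} weights, but
our weights are fractions. The new step is to trade a fractional weight for a choice of
time scales. If $K(t)$ is close to the identity, then a product of copies
$K(c_it)^{\pm1}$ depends only on the moments $\sum_i\pm c_i^{\,j}$. So it is enough to
find a mixture with weights $\pm1$ that has the same moments as a point mass of weight
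$\lambda$. We read one off from a rational approximation to the generating function
$(1-z)^{-\lambda}$. This moment problem is classical and goes back to Markov
(see~\cite{KN}).

Each doubling costs a factor $O(k^3)$, and $\log_2k$ doublings cost $\exp(O(\log^2k))$.
A recursion of the same shape was used by Dud\'ik and Schulman~\cite{DS} to build two
binary strings of length $\exp(O(\log^2k))$ with equal $k$-decks. They are free to choose
both strings, and they find their templates by the pigeonhole principle. Here one side
of the equation is the prescribed series $e^{tH}$, so a direct construction is needed.

Theorems~\ref{thm:sim} and~\ref{thm:local} follow from Theorem~\ref{thm:main} and the
commutator error bound of Childs et al.~\cite{CSTWZ}. Because our order grows with
$1/\epsilon$, we include a proof of that bound with explicit dependence on $k$.

\paragraph*{Notation}
Let $\cA$ be the real algebra of polynomials in non-commuting symbols
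$H_1,\dots,H_\Gamma$, and let $\cA[[t]]$ be the formal power series in a central variable
$t$ with coefficients in $\cA$. We write $F\equiv_kG$ if $F-G\in t^{k+1}\cA[[t]]$. Thus
$S$ has order $k$ if $S\equiv_ke^{tH}$. A series with constant term $1$ has an inverse and
a logarithm in $\cA[[t]]$. A composition of size $m'$ of a composition of size $m$ of $S$
is a composition of size $mm'$ of $S$. Finally, $\ad_BX=[B,X]$, and $\|\cdot\|$ is the
operator norm.

\section{Order Doubling and Unweighted Mixtures}\label{sec:double}

We prove a statement about arbitrary series, which covers Theorems~\ref{thm:main}
and~\ref{thm:lie} at once. The reader may keep in mind the case $d=1$, $Z=H$.

\begin{theorem}[Order Doubling]\label{thm:double}
Let $k\ge d\ge1$ and $Z\in\cA$, and let $S\in\cA[[t]]$ satisfy $S\equiv_ke^{t^dZ}$. Then
there is a composition $S^+$ of $S$, of size at most
\[
4\cdot12^{d^2}(k+1)^{d+2},
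\]
such that $S^+\equiv_{2k+1}e^{t^dZ}$. Its step sizes and signs depend only on $d$ and $k$.
\end{theorem}

Before proving this, we deduce the main theorem from it.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The Lie--Trotter formula has order $2^1-1$. Theorem~\ref{thm:double} with $d=1$ takes
order $2^u-1$ to order $2^{u+1}-1$ and multiplies the size by at most $48\cdot8^u$.
Applying it for $u=1,\dots,s-1$ gives order $2^s-1\ge k$ and size at most
\[
48^{s-1}\,8^{s(s-1)/2}\le2^{3s^2/2+5s}.
\]
Each factor $S_1(ct)^{\pm1}$ consists of $\Gamma$ exponentials with coefficient $\pm c$,
where $0<c\le1$.
\end{proof}

\begin{remark}
The step sizes cannot lie on a coarse grid. Take $\Gamma=2$, and let $s_j$ be the sum of
the coefficients of $H_1$ that precede position $j$. Comparing the coefficients of
$H_1^rH_2$ shows that order $k$ requires $\sum_{j:\gamma_j=2}a_js_j^r=1/(r+1)$ for all
$r<k$. So if every $a_j$ is a multiple of $1/Q$, then $Q$ is divisible by every prime up
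to $k$.
\end{remark}

\subsection{Reduction to a Mixture}

Fix $d,k,Z$ and $S$ as in Theorem~\ref{thm:double}, and put
\[
M=12^d(k+1),\qquad R_m(t)=S(t/m)^{m^d}\quad(m=1,2,\dots).
\]
Then $R_m$ is a composition of $S$ of size $m^d$. We will mix $R_M$ with
$R_1,\dots,R_{k+1}$. The first lemma supplies the weights.

\begin{lemma}[Small Weights]\label{lem:weights}
There are rational numbers $\lambda_1,\dots,\lambda_{k+1}\in(-1,1)$ such that, with
$\lambda_0=1-\sum_{i\ge1}\lambda_i$,
\begin{equation}\label{eq:weights}
\lambda_0M^{d-j}+\sum_{i=1}^{k+1}\lambda_i\,i^{\,d-j}=0
\qquad\text{for }k+1\le j\le2k+1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $x_0=1/M$ and $x_i=1/i$ for $1\le i\le k+1$. Let $\ell_1,\dots,\ell_{k+1}$ be the
Lagrange basis polynomials for the nodes $x_1,\dots,x_{k+1}$. Put $\kappa=k+1-d$ and
\[
v_i=(i/M)^{\kappa}\,\ell_i(x_0).
\]
For $0\le r\le k$ we have $x_0^r=\sum_i\ell_i(x_0)x_i^r$, and hence
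\begin{equation}\label{eq:lagrange}
x_0^{\kappa+r}=\sum_{i=1}^{k+1}v_i\,x_i^{\kappa+r}.
\end{equation}
Since $0<x_0<x_h$ for $1\le h\le k+1$,
\[
|\ell_i(x_0)|\le\prod_{h\ne i}\frac{1/h}{|1/i-1/h|}
=\prod_{h\ne i}\frac{i}{|h-i|}
=\frac{i^k}{(i-1)!\,(k+1-i)!}.
\]
Summing over $i$ gives $\sum_i|\ell_i(x_0)|\le2^k(k+1)^k/k!\le(2e)^k$. The last step uses
$(k+1)^k/k!=\prod_{h=1}^k(1+1/h)^h\le e^k$.

Next, $d\kappa-k=(d-1)(k-d)\ge0$, so $(i/M)^\kappa\le12^{-d\kappa}\le12^{-k}$. Therefore
\[
\sum_i|v_i|\le(e/6)^k<1/2 .
\]
Let $v=\sum_iv_i$ and $\lambda_i=-v_i/(1-v)$. Then $|\lambda_i|<1$ for $i\ge1$, and
$\lambda_0=1/(1-v)$. Equation~\eqref{eq:weights} is~\eqref{eq:lagrange} with $r=j-k-1$,
divided by $1-v$.
\end{proof}

\begin{lemma}[Exact Mixture]\label{lem:mixture}
For every $m$ we have $R_m\equiv_ke^{t^dZ}$. With the weights of
Lemma~\ref{lem:weights},
\[
\lambda_0R_M+\sum_{i=1}^{k+1}\lambda_iR_i\equiv_{2k+1}e^{t^dZ}.
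\]
\end{lemma}

\begin{proof}
Since $S\equiv_ke^{t^dZ}$, we can write $\log S(t)=t^dZ+\sum_{j\ge k+1}t^jE_j$ with
$E_j\in\cA$. Then
\[
R_m=\exp\bigl(t^dZ+X_m\bigr),\qquad X_m=\sum_{j\ge k+1}m^{d-j}\,t^jE_j .
\]
Expand the exponential and group the terms by the number of factors $X_m$ that they
contain. The terms with no such factor sum to $e^{t^dZ}$. The terms with exactly one sum
to $\cL(X_m)$, where
\[
\cL(X)=\sum_{a,b\ge0}\frac{(t^dZ)^a\,X\,(t^dZ)^b}{(a+b+1)!}.
\]
The other terms are divisible by $t^{2k+2}$. Hence
\[
R_m\equiv_{2k+1}e^{t^dZ}+\cL(X_m).
\]
The map $\cL$ is linear and preserves divisibility by powers of $t$, which gives the
first claim. By~\eqref{eq:weights}, the series $\lambda_0X_M+\sum_i\lambda_iX_i$ is
divisible by $t^{2k+2}$. The weights sum to $1$, so the second claim follows.
\end{proof}

\subsection{Removing the Weights}

The next lemma says that a point mass of weight $\lambda$ at $1$ has the same moments, up
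to a given degree, as a small mixture with weights $\pm1$. The zeroth moment is excluded.

\begin{lemma}[Unweighted Mixtures]\label{lem:moments}
Let $0<\lambda<1$ and $r\ge1$. There are points
$0<\beta_1<\alpha_1<\beta_2<\dots<\alpha_{r-1}<\beta_r<1$ such that
\[
\sum_{i=1}^r\beta_i^{\,j}-\sum_{i=1}^{r-1}\alpha_i^{\,j}=\lambda
\qquad\text{for }1\le j\le2r-1 .
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the probability distribution on $(0,1)$ with density proportional to
$y^{\lambda-1}(1-y)^{-\lambda}$. Its $j$th moment is
$\lambda(\lambda+1)\cdots(\lambda+j-1)/j!$, which is the coefficient of $z^j$ in
$(1-z)^{-\lambda}$.

We use Gauss quadrature~\cite[Theorems 3.3.1, 3.4.1 and 3.4.2]{Szego}. It provides nodes
$0<\beta_1<\dots<\beta_r<1$ and weights $\omega_i>0$ such that
$\int f\,d\nu=\sum_i\omega_if(\beta_i)$ for every polynomial $f$ of degree at most
$2r-1$. Consequently
\[
Q(z):=\sum_{i=1}^r\frac{\omega_i}{1-\beta_iz}=(1-z)^{-\lambda}+O(z^{2r}).
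\]
The function $y\mapsto\sum_i\omega_i/(y-\beta_i)$ goes from $+\infty$ to $-\infty$ on each
interval $(\beta_i,\beta_{i+1})$, so it has a zero $\alpha_i$ there. Thus
$Q(1/\alpha_i)=0$ for $1\le i\le r-1$. Now $Q(z)\prod_i(1-\beta_iz)$ is a polynomial of
degree at most $r-1$ with constant term $1$, and we have found $r-1$ of its zeros. Hence
\[
Q(z)=\frac{\prod_{i=1}^{r-1}(1-\alpha_iz)}{\prod_{i=1}^{r}(1-\beta_iz)} .
\]
Taking logarithms of the two expressions for $Q$ gives
\[
\sum_{j\ge1}\frac{z^j}{j}\Bigl(\sum_i\beta_i^{\,j}-\sum_i\alpha_i^{\,j}\Bigr)
=\lambda\sum_{j\ge1}\frac{z^j}{j}+O(z^{2r}).
\]
Comparing coefficients proves the lemma.
\end{proof}

For example, when $\lambda=1/2$ and $r=2$, the points are
$\beta_{1,2}=(1\mp1/\sqrt2)/2$ and $\alpha_1=1/2$.

We will use the following fact twice. If $X$ and $Y$ are divisible by $t^{k+1}$, then
\begin{equation}\label{eq:add}
(1+X)(1+Y)\equiv_{2k+1}1+X+Y,\qquad(1+X)^{-1}\equiv_{2k+1}1-X .
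\end{equation}

\begin{lemma}[Fractional Powers]\label{lem:power}
Let $K\in\cA[[t]]$ satisfy $K\equiv_k1$, and let $|\lambda|<1$. There is a composition
$K^{[\lambda]}$ of $K$, of size at most $2k+1$, such that
\[
K^{[\lambda]}\equiv_{2k+1}1+\lambda(K-1).
\]
Its step sizes and signs depend only on $k$ and $\lambda$.
\end{lemma}

\begin{proof}
For $\lambda=0$ take the empty product. For $\lambda>0$, apply Lemma~\ref{lem:moments}
with $r=k+1$ and put
\[
K^{[\lambda]}(t)=\prod_{i=1}^{k+1}K(\beta_it)\ \prod_{i=1}^{k}K(\alpha_it)^{-1}.
\]
Write $K(t)=1+\sum_{j\ge k+1}t^jY_j$ with $Y_j\in\cA$. By~\eqref{eq:add},
\[
K^{[\lambda]}\equiv_{2k+1}
1+\sum_{j=k+1}^{2k+1}\Bigl(\sum_i\beta_i^{\,j}-\sum_i\alpha_i^{\,j}\Bigr)t^jY_j
=1+\lambda\sum_{j=k+1}^{2k+1}t^jY_j .
\]
For $\lambda<0$ take the inverse of $K^{[-\lambda]}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:double}]
For $1\le i\le k+1$ let $K_i=R_iR_M^{-1}$. By the first part of Lemma~\ref{lem:mixture},
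$K_i\equiv_k1$. With the weights of Lemma~\ref{lem:weights}, define
\[
S^+=K_1^{[\lambda_1]}K_2^{[\lambda_2]}\cdots K_{k+1}^{[\lambda_{k+1}]}\,R_M .
\]
By Lemma~\ref{lem:power}, then~\eqref{eq:add}, and then Lemma~\ref{lem:mixture},
\[
S^+\equiv_{2k+1}\Bigl(1+\sum_{i=1}^{k+1}\lambda_i(K_i-1)\Bigr)R_M
=\lambda_0R_M+\sum_{i=1}^{k+1}\lambda_iR_i
\equiv_{2k+1}e^{t^dZ}.
\]
Each $K_i$ is a composition of $S$ of size at most $2M^d$. So $S^+$ is a composition of
$S$ of size at most
\[
(k+1)(2k+1)\cdot2M^d+M^d\le4(k+1)^2M^d=4\cdot12^{d^2}(k+1)^{d+2}.
\]
No choice that we made depended on $S$ or $Z$.
\end{proof}

\subsection{Lower Bound for Black-Box Recursions}

The construction uses nothing about $S$ except its order. We now show that a recursion of
this kind cannot reach polynomial length. Say that step sizes $c_1,\dots,c_m$ and signs
$\sigma_1,\dots,\sigma_m$ form a \emph{$(k,k')$-rule} if
$\prod_iS(c_it)^{\sigma_i}\equiv_{k'}e^{tH}$ for every series $S\equiv_ke^{tH}$.

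\begin{proposition}\label{prop:lower}
If $k'>k\ge 1$, then a $(k,k')$-rule has size at least $k'-k+1$. Consequently, let
$1=k_0<k_1<\dots<k_u=k$ satisfy $k_{i+1}\le2k_i+1$. For large $k$, nesting
$(k_i,k_{i+1})$-rules gives a composition of size $\exp(\Omega(\log^2k))$.
\end{proposition}

\begin{proof}
Apply the rule to $S(t)=\exp((t+t^j)H)$, where $k<j\le k'$. This gives
$\sum_i\sigma_ic_i=1$ and $\sum_i\sigma_ic_i^{\,j}=0$. Suppose that the $c_i$ take at
most $k'-k$ distinct values. These values are nonzero, so by the Vandermonde determinant
the signs attached to each value sum to zero. This contradicts $\sum_i\sigma_ic_i=1$.

For the second part let $n_i=k_i+1$, so that $n_0=2$ and $n_{i+1}\le2n_i$. Fix $s\ge1$
with $4^{s+1}\le k+1$, and consider the steps $i$ with $4^s\le n_i<4^{s+1}$. The first of
them starts below $2\cdot4^s$, and the last ends at or above $4^{s+1}$. The product of
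their sizes is therefore at least
\[
\prod_i(1+n_{i+1}-n_i)\ge\sum_i(n_{i+1}-n_i)\ge4^s.
\]
Multiplying over $s$ completes the proof.
\end{proof}

\section{Applications to Hamiltonian Simulation}\label{sec:sim}

In this section the $H_\gamma$ are Hermitian matrices. We substitute $-iH_\gamma$ for the
symbol $H_\gamma$, so that every product formula is unitary for real $t$. Define
\[
C_k=\sum_{\gamma_0,\dots,\gamma_k}
\bigl\|[H_{\gamma_k},\dots[H_{\gamma_1},H_{\gamma_0}]\dots]\bigr\| .
\]
The following is a version of the commutator bound of Childs et al.~\cite{CSTWZ}. It is
proved in Appendix~\ref{app:error}.

\begin{lemma}[One-Step Error]\label{lem:error}
Let $W$ be a product formula of order $k$ with coefficients in $[-1,1]$, in which each
term occurs at most $\Upsilon$ times. Then for all $t\ge0$,
\[
\|W(t)-e^{-itH}\|\le C_k\,(\Upsilon t)^{k+1}.
\]
\end{lemma}

Both simulation theorems are special cases of the next statement.

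\begin{theorem}[Simulation from Commutator Growth]\label{thm:growth}
Suppose that $g>0$ and that $C_k\le\Lambda(kg)^k$ for all $k\ge1$. Let $T,\epsilon>0$ and
$L=\log_2(4+\Lambda T/\epsilon)$. There is a product of
$\Gamma\lceil gT\rceil\cdot\exp(O(\log^2L))$ exponentials that is within $\epsilon$ of
$e^{-iTH}$.
\end{theorem}

\begin{proof}
Let $W$ be the formula of order $k$ from Theorem~\ref{thm:main}, and let $\Upsilon$ be its
size as a composition. Each term occurs $\Upsilon$ times in $W$. Since
$\log\Upsilon=O(\log^2k)$, we can choose $k=O(L)$ so that
$\Upsilon\,2^{-k}\le2^{-L}$. For this $k$ we have $\Upsilon=\exp(O(\log^2L))$.

Put $r=2k\Upsilon\lceil gT\rceil$ and $t=T/r$, so that $kg\Upsilon t\le1/2$. The errors of
unitary steps add, and so Lemma~\ref{lem:error} gives
\[
\|W(t)^r-e^{-iTH}\|\le r\cdot\Lambda\Upsilon t\,(kg\Upsilon t)^k
\le\Lambda T\,\Upsilon\,2^{-k}\le\Lambda T\,2^{-L}\le\epsilon .
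\]
The number of exponentials is $\Gamma\Upsilon r=2k\Upsilon^2\,\Gamma\lceil gT\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
From $\|[X,Y]\|\le2\|X\|\|Y\|$ we get $C_k\le\Lambda(2\Lambda)^k$. Apply
Theorem~\ref{thm:growth} with $g=2\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
A nested commutator $X$ of $h$ terms is supported on at most $hw$ qubits. Only terms that
touch one of these qubits can fail to commute with $X$, and their total norm is at most
$hwJ$. Hence $\sum_\gamma\|[H_\gamma,X]\|\le2hwJ\|X\|$. By induction,
\[
C_k\le\Lambda\,k!\,(2wJ)^k\le\Lambda(2kwJ)^k .
\]
Apply Theorem~\ref{thm:growth} with $g=2wJ$, and note that $\Lambda\le nJ$.
\end{proof}

\begin{remark}
In the bounded-degree case, the terms split into $O(1)$ classes such that the terms in
each class have disjoint supports. If we list them class by class, then the Lie--Trotter
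formula has constant depth. For $T\ge1$ the whole circuit then has depth
$T\cdot\exp(O((\log\log(nT/\epsilon))^2))$.
\end{remark}

\begin{remark}
Exact coefficients are not needed for simulation. In a product of $N$ exponentials,
changing every angle by at most $\epsilon/(N\Lambda)$ changes the product by at most
$\epsilon$.
\end{remark}

\section{Extending the Formulas to Lie Polynomials}\label{sec:lie}

\begin{theorem*}[Restatement of Theorem~\ref{thm:lie}]
Let $Z$ be a real homogeneous Lie polynomial of degree $d$. For every $k\ge2$ there is a
product formula $S$ of length $\exp(O_Z(\log^2k))$ with $S\equiv_ke^{t^dZ}$.
\end{theorem*}

\begin{proof}
We first build a formula of order $d$ in the standard way. If $U\equiv_a1+t^aX$ and
$V\equiv_b1+t^bY$ with $a,b\ge1$, then
\[
UVU^{-1}V^{-1}\equiv_{a+b}1+t^{a+b}[X,Y].
\]
Start from the exponentials $e^{ctH_\gamma}\equiv_11+ctH_\gamma$ and iterate this
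identity. For any real multiple $X$ of a nested commutator of $d$ terms, we obtain a
product formula that is $\equiv_d1+t^dX$. Now write $Z$ as a sum of such multiples and
multiply the corresponding formulas. The result is a product formula
$S_0\equiv_d1+t^dZ\equiv_de^{t^dZ}$, whose length depends only on $Z$.

Next apply Theorem~\ref{thm:double} repeatedly. After $u$ applications the order is
$2^u(d+1)-1$, so $O(\log k)$ applications reach order $k$. Each of them multiplies the
length by at most $4\cdot12^{d^2}(k+1)^{d+2}$.
\end{proof}

\section{Conclusion}

Product formulas of order $k$ exist with length $\exp(O(\log^2k))$, although they must
satisfy exponentially many polynomial equations. The reason is that, while the order is
being doubled, all of these equations reduce to two moment problems in one variable. One
determines the weights of a mixture, and the other removes them.

We have not determined the optimal length. For $\Gamma\ge2$, the only unconditional lower
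bound we offer is $N\ge k$, which holds because the alternating word $H_1H_2H_1\cdots$ of
length $k$ must have a nonzero coefficient. Whether polynomial length is possible remains
open. Proposition~\ref{prop:lower} shows that it cannot be reached by black-box rules that
at most double the order. It would also be interesting to know whether fractional powers
can shorten formulas at the small orders used in practice.

\appendix

\section{The One-Step Error: Technical Details}\label{app:error}

We prove Lemma~\ref{lem:error}, following the method of~\cite{CSTWZ}. Put $A=-iH$ and
$B_j=-iH_{\gamma_j}$, so that $W(t)=e^{a_1tB_1}\cdots e^{a_NtB_N}$. Write $\ad_j$ for
$\ad_{B_j}$. For real $\theta$, the map $e^{\theta\ad_j}$ is conjugation by a unitary, so
it preserves the operator norm.

\begin{claim}\label{claim:taylor}
Let $X$ be a matrix, and let $0\le j\le N$ and $k\ge0$. There is a matrix polynomial $P$
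of degree less than $k$ such that, for all $t\ge0$,
\[
\bigl\|e^{a_1t\ad_1}\cdots e^{a_jt\ad_j}X-P(t)\bigr\|
\le t^k\sum_{1\le h_1\le\dots\le h_k\le j}\|\ad_{h_1}\cdots\ad_{h_k}X\| .
\]
For $k=0$ we take $P=0$ and read the right side as $\|X\|$.
\end{claim}

\begin{proof}
The case $k=0$ holds because the maps preserve the norm. For $k\ge1$ we use induction on
$j$, simultaneously for all $k$ and $X$. If $j=0$, take $P=X$. If $j\ge1$, then Taylor's
theorem with integral remainder and $|a_j|\le1$ give
\[
e^{a_jt\ad_j}X=\sum_{r=0}^{k-1}\frac{(a_jt)^r}{r!}\ad_j^rX+Y(t),
\qquad\|Y(t)\|\le t^k\|\ad_j^kX\| .
\]
Apply the remaining $j-1$ maps to both sides. They do not change the norm of $Y(t)$, and
the bound on $Y(t)$ is the term $h_1=\dots=h_k=j$ of the claimed sum. For each $r<k$,
apply the induction hypothesis to $\ad_j^rX$ with $k-r$ in place of $k$. After
multiplication by $(a_jt)^r/r!$, the polynomial part has degree less than $k$. The
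remainder is bounded by those terms of the claimed sum in which exactly $r$ of the indices
equal $j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:error}]
Let $G(t)=W'(t)W(t)^{-1}$. By the product rule,
\[
G(t)=\sum_{j=1}^Na_j\,e^{a_1t\ad_1}\cdots e^{a_{j-1}t\ad_{j-1}}B_j .
\]
Apply Claim~\ref{claim:taylor} to each summand. A given sequence of $k+1$ terms of the
Hamiltonian arises from at most $\Upsilon^{k+1}$ index tuples $(h_1,\dots,h_k,j)$. So
there is a polynomial $P$ of degree less than $k$ with
\[
\|G(t)-P(t)\|\le\Upsilon^{k+1}C_k\,t^k\qquad(t\ge0).
\]
Since $W$ has order $k$, we have $W(t)=e^{tA}+O(t^{k+1})$ and $W'(t)=Ae^{tA}+O(t^k)$ as
$t\to0$. Hence $G(t)=A+O(t^k)$, which forces $P=A$. Finally,
\[
\frac{d}{dt}\bigl(e^{-tA}W(t)\bigr)=e^{-tA}\bigl(G(t)-A\bigr)W(t),
\]
and $e^{-tA}$ and $W(t)$ are unitary. Therefore
\[
\|W(t)-e^{tA}\|\le\int_0^t\|G(u)-A\|\,du\le C_k(\Upsilon t)^{k+1}.\qedhere
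\]
\end{proof}

\end{document}
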